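\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem*{thmA}{Theorem \ref{mainA}}
\newtheorem*{thmB}{Theorem \ref{mainB}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{df}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\of}{\mathfrak{o}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\ep}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\vol}{\mathrm{vol}}
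\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\title{Test vectors and sup-norms of cusp forms on $\GL_n$\\ in the level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL_n$ over $\Q$, spherical at infinity with bounded parameter, which has vectors fixed by the principal congruence subgroup of level $q$. For $n\geqslant5$, we show that the largest sup-norm of an $L^2$-normalised form of level $q$ in $\pi$ is $q^{n(n^2-1)/12+o(1)}L(1,\pi,\mathrm{Ad})^{-1/2}$. For $n\geqslant4$, we also determine the sup-norm, and the $L^r$-norms for large $r$, of forms of minimal type. The large values come from explicit Whittaker functions whose local Rankin--Selberg integrals can be computed exactly.
\end{abstract}

\section{Introduction}

The sup-norm problem asks how large an $L^2$-normalised cusp form can be, in terms of its eigenvalue or its level. Following Iwaniec--Sarnak \cite{IS}, much work has gone into saving a small power over the \emph{local bound}, which is the bound that holds on compact sets for general reasons (cf.\ \cite{BM}, \cite{BHMM} for $\GL_n$). On the whole space the answer is different. Brumley--Templier \cite{BT} discovered that, for large $n$, Maass forms of large eigenvalue exceed the local bound high in the cusp. The global upper bound of Blomer--Harcos--Maga \cite{BHM} has a larger exponent than their lower bound.

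This paper concerns the level aspect. For $n=2$, Templier \cite{Te} found large values of certain newforms. Hu--Nelson--Saha \cite{HNS} proved that holomorphic forms of \emph{minimal type} and conductor $C$ have sup-norm $C^{1/8+o(1)}$. For $n\geqslant3$, Hu \cite{Hu} improved the local bound $C^{(n-1)/4}$ for forms of minimal type on compact sets, and Toma \cite{To} improved the local bound for Hecke congruence subgroups in the bulk of the space. We know of no earlier determination of the order of the global sup-norm in the level aspect for $n\geqslant3$. Here we determine it for principal congruence subgroups and for forms of minimal type.

We first fix the normalisations. Norms are taken for the invariant probability measure on $X=\R_{>0}\GL_n(\Q)\backslash\GL_n(\A)$. We fix $T>0$, and consider cuspidal automorphic representations $\pi$ occurring in $L^2(X)$ such that $\pi_\infty$ has an $\mathrm{O}(n)$-fixed vector and a Langlands parameter of norm at most $T$. We put
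\[\LL(\pi)=\mathrm{Res}_{s=1}L(s,\pi\times\pi^\vee)=L(1,\pi,\mathrm{Ad}),\]
the $L$-functions being taken without their archimedean factors. Let $V(\pi,q)$ be the space of forms in $\pi$ fixed by $\mathrm{O}(n)$ and by the principal congruence subgroup of level $q$. Classically, its elements are tuples of Hecke--Maass cusp forms for $\Gamma(q)\subset\SL_n(\Z)$.

\begin{thmA}
Let $n\geqslant5$ and $q\geqslant2$, and suppose that $V(\pi,q)\neq0$. Then
\[\max_{0\neq\varphi\in V(\pi,q)}\frac{\|\varphi\|_\infty}{\|\varphi\|_2}=q^{\frac{n(n^2-1)}{12}+o(1)}\,\LL(\pi)^{-1/2},\]
uniformly in $\pi$. The lower bound holds for all $n\geqslant2$.
\end{thmA}

The power of $q$ is essentially $[\SL_n(\Z):\Gamma(q)]^{n/12}$. There is no condition on the factorisation of $q$ or on the ramified components of $\pi$, and no unproved hypothesis is used. As $\LL(\pi)\ll q^\ep$, the lower bound also holds without the factor $\LL(\pi)^{-1/2}$. The estimate $\LL(\pi)\gg q^{-\ep}$ is only conjectured in general, and the theorem shows that it is equivalent to the upper bound without this factor. It is trivially true for the twists of a fixed representation by even Dirichlet characters.

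The second result concerns individual forms. Forms of minimal type (Definition \ref{defmin}) are those whose ramified components lie in the extended maximal simple types of minimax cuspidal representations. For such a form, let $C$ be the conductor of $\pi$, and let $b$ be the product of the ramified primes whose exponent in $C$ is not divisible by $2n$. Thus $b$ is bounded in the depth aspect, and $b=1$ in the direct analogue of the setting of \cite{HNS}. Put $r_4=14$, and $r_n=4+6/(n-3)$ for $n\geqslant5$.

\begin{thmB}
Let $n\geqslant4$ and $r_n\leqslant r\leqslant\infty$. If $\varphi\in\pi$ is of minimal type, then
\[\frac{\|\varphi\|_r}{\|\varphi\|_2}=C^{(n-1)\left(\frac{2n-1}{24}-\frac{2n+5}{12r}\right)+o(1)}\,b^{O(1)}\,\LL(\pi)^{-1/2}.\]
The lower bound holds for all $n\geqslant2$ and $2\leqslant r\leqslant\infty$.
\end{thmB}

For $r=\infty$ the exponent is $(n-1)(2n-1)/24$. At $n=2$ this is the exponent $1/8$ of \cite{HNS}. For $n\geqslant4$ it exceeds $(n-1)/4$, so the bound of \cite{Hu} does not extend to the whole space. For $r=4$ the lower bound has exponent $(n-1)(2n-7)/48$, so $L^4$-norms grow polynomially in the depth aspect as soon as $n\geqslant4$.

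Our starting point is the test vector theorem of Kurinczuk--Matringe \cite{KM}. They observed that the Whittaker functions of Pa\v{s}k\=unas--Stevens \cite{PS} have such small support that their Rankin--Selberg integrals can be evaluated exactly, as a volume times the local $L$-factor. In \cite{KM} the volume has to be prime to $\ell$. Here it is its size that matters, because it is the ratio of the squared $L^2$-norm of the Whittaker function to its squared maximum. In Section \ref{SecTypes} we choose a basis in which this size is visible. In Section \ref{SecWhit} we evaluate the integral, and do the same for a suitable vector in an arbitrary generic representation. The lower bounds follow in Section \ref{SecLower}, by the passage from cusp forms to Whittaker functions used in \cite{Te} and \cite{BT}. For Theorem \ref{mainA} this step is close to the lower bounds for Fourier coefficients of Assing--Blomer--Nelson \cite{ABN}; on the way we remove the assumption $p>2n$ from their local nonvanishing theorem (Remark \ref{remABN}).

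The matching upper bounds are proved in Sections \ref{SecUpper} and \ref{SecMain}. We do not sum the Whittaker expansion. We use the Rankin--Selberg integral a second time, with a Schwartz function attached to a single cusp, to bound the $L^2$-mass of $\varphi$ near a given point. A mean value inequality and a lattice point count, as in the usual local bound (cf.\ \cite{BT}, \cite{BHM}), turn this into a pointwise estimate. The logarithm of this estimate is a convex function of the position in the cusp. In the stated ranges of $n$ and $r$, it is largest exactly where the test vector is supported, and there it agrees with the lower bound.

We do not determine the order of the sup-norm for smaller $n$, where the bulk of the space competes with the cusp, nor for newforms, nor for individual vectors in types which are not minimax.

\section{Notations}

Let $G=\GL_n$ with $n\geqslant2$, and let $N$ be its group of upper triangular unipotent matrices. Put $\eta_n=(0,\dots,0,1)$, and let $P=\{g:\eta_ng=\eta_n\}$. Let $K_\infty=\mathrm{O}(n)$, $K_p=G(\Z_p)$ and $K_f=\prod_pK_p$. The principal congruence subgroups of level $q$ of the last two groups are $K_p(q)$ and $K(q)$. Right translation is denoted by $\rho$.

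Let $\psi=\prod_v\psi_v$ be the standard character of $\A/\Q$, so that the kernel of $\psi_p$ is $\Z_p$. For $u\in N$ put $\psi(u)=\psi(\sum_iu_{i,i+1})$. For $t$ diagonal put $\psi_t(u)=\psi(tut^{-1})$ and $\delta(t)=\prod_{i<j}|t_i/t_j|$. Two constants occur throughout:
\[\dd=\frac{n(n-1)}2,\qquad\hh=\sum_{i<j}(j-i)=\frac{n(n^2-1)}6.\]
For $y\in\R_{>0}^{n-1}$, let $a(y)$ be the diagonal matrix with last entry $1$ and successive ratios $a_k/a_{k+1}=y_k$. We put
\[y_{ij}=y_i\cdots y_{j-1}\quad(i<j),\qquad D(y)=\det a(y)=\prod_ky_k^k,\qquad\Pi(y)=\prod_ky_k^{n/2}.\]
Implied constants may depend on $n$, $T$, $r$ and $\ep$, where $\ep>0$ is arbitrarily small. We write $q^{o(1)}$ for a factor which is $\gg q^{-\ep}$ and $\ll q^\ep$ for every $\ep$. A product of bounded positive factors, bounded away from zero and indexed by the primes dividing $q$, is $q^{o(1)}$. The exponents in $q^{O(\ep)}$ and $b^{O(1)}$ do not depend on $\ep$.

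\section{Normalisation of Haar measures}

We give $K_p$, $N(\Z_p)$, $\Z_p$ and $N(\Q)\backslash N(\A)$ volume one. If $H$ is a compact open subgroup of $G(\Q_p)$, $t$ is diagonal and $F$ is left $N(\Q_p)$-invariant, then
\begin{equation}\label{coset}
\int_{N\backslash NtH}F(g)\,dg=\frac1{\delta(t)\,\vol(N\cap H)}\int_HF(th)\,dh.
\end{equation}

Let $g^\iota=w\,{}^tg^{-1}w$, where $w$ is the antidiagonal permutation matrix. Fix a compact $\iota$-stable set $N_0\subset N(\R)$ containing a fundamental domain for $N(\Z)$, and put
\[\Sg=\{ua(y):u\in N_0,\ y_k\geqslant\sqrt3/2\text{ for all }k\}.\]
By reduction theory $\Sg K_\infty\times K_f$ maps onto $X$ with bounded multiplicity. Hence, for a right $K_\infty$-invariant function $F\geqslant0$ on $X$,
\begin{equation}\label{siegel}
\int_XF\asymp\int_{\Sg\times K_f}F(ua(y)\kappa)\,\delta(a(y))^{-1}du\,d^\times y\,d\kappa.
\end{equation}
Up to the centre, $\iota$ preserves $\Sg$ and reverses the order of the $y_k$.

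\section{Rankin--Selberg integrals and $L^2$-norms}\label{SecRS}

Let $\pi$ be as in the introduction, with parameter $\mu$ at infinity. Let $q\geqslant2$ be such that $V(\pi,q)\neq0$, and let $S$ be the set of primes dividing $q$. For $\varphi\in V(\pi,q)$ we have
\[W_\varphi(g)=\int_{N(\Q)\backslash N(\A)}\varphi(ug)\psi(u)^{-1}du=(W_\mu\otimes W_S\otimes W^S)(g).\]
Here $W_\mu$ is Jacquet's completed spherical Whittaker function, which is entire in $\mu$, and $W^S$ is spherical with $W^S(1)=1$. The map $\varphi\mapsto W_S$ is a bijection from $V(\pi,q)$ to $\bigotimes_{p\in S}W(\pi_p,\psi_p)^{K_p(q)}$.

Let $\Phi_S\geqslant0$ be a nonzero Schwartz function on $\Q_S^n$ supported in $\Z_S^n$. Let $\Phi$ be its product with the standard Gaussian on $\R^n$ and with the functions $\1_{\Z_p^n}$, $p\notin S$. For real $s>1$ put
\[I(s,\varphi,\Phi_S)=\int_{P(\Q)\backslash G(\A)}|\varphi(g)|^2\Phi(\eta_ng)|\det g|^sdg.\]
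We write $I_\infty(s)$, $I_p(s,W_p,\Phi_p)$ and $I_S(s,W_S,\Phi_S)$ for the local integrals of $|W(g)|^2\Phi(\eta_ng)|\det g|^s$ over $N\backslash G$. We use the following known results.

\begin{enumerate}
\item[(a)] (Jacquet--Shalika \cite{JS}.) The local integrals converge for $s\geqslant1$, and for $s>1$
\[I(s,\varphi,\Phi_S)=I_\infty(s)\,I_S(s,W_S,\Phi_S)\,L^S(s,\pi\times\pi^\vee).\]
Up to a positive constant depending only on $n$, this also equals $\int_X|\varphi|^2E(\cdot,s)$, where
\[E(g,s)=|\det g|^s\int_0^\infty\sum_{0\neq\xi\in\Q^n}\Phi(z\xi g)z^{ns}d^\times z.\]
Its residue at $s=1$ is $c_n\|\varphi\|_2^2\int\Phi_S$, with $c_n>0$ depending only on $n$.
\item[(b)] (\cite{LRS}, \cite{MS}.) We have $|\mathrm{Re}\,\mu_i|\leqslant\frac12-\frac1{n^2+1}$. For every $p$, the inverse roots of $L(s,\pi_p\times\pi_p^\vee)$ have modulus at most $p^{1-2/(n^2+1)}$. In particular this local factor is $\asymp1$ for $s\geqslant1$.
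\item[(c)] (Stade \cite{St}.) For $s\geqslant1$ and $\mu$ as in (b), $I_\infty(s)$ is a fixed positive multiple of $\prod_{i,j}\Gamma_\R(s+\mu_i+\overline{\mu_j})$.
\item[(d)] (Li \cite{Li}.) Both $L(1+\ep,\pi\times\pi^\vee)$ and $\LL(\pi)$ are $\ll q^\ep$. Here we use that the conductor of $\pi$ is at most $q^n$, as $\pi_p$ has depth at most $v_p(q)-1$ for $p\in S$.
\end{enumerate}

By (b), the parameter $\mu$ lies in a fixed compact set on which the gamma factors in (c) are finite and nonzero. For each $\mu$ in this set, $W_\mu$ is real analytic and nonzero. By continuity in $\mu$ we obtain
\begin{equation}\label{arch}
I_\infty(s)\asymp1\quad(1\leqslant s\leqslant2),\qquad\int_{[1,2]^{n-1}}|W_\mu(a(y))|^2d^\times y\asymp1.
\end{equation}

We also need the following restriction on supports. If $W\in W(\pi_p,\psi_p)$ is fixed by $K_p(q)$, then for $u\in N(\Q_p)$, $a$ diagonal and $\kappa\in K_p$,
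\begin{equation}\label{support}
W(ua\kappa)\neq0\ \Longrightarrow\ |a_i/a_{i+1}|_p\leqslant|q|_p^{-1}\text{ for all }i.
\end{equation}
Indeed $\rho(\kappa)W$ is fixed by $K_p(q)$, so $\psi_a$ must be trivial on $N\cap K_p(q)$.

\begin{prop}\label{RS}
For $0\neq\varphi\in V(\pi,q)$ we have:
\begin{enumerate}
\item $\|\varphi\|_2^2=q^{o(1)}\LL(\pi)\,I_S(1,W_S,\Phi_S)\big/\!\int\Phi_S$.
\item $I(1+\ep,\varphi,\Phi_S)\ll q^{O(\ep)}\LL(\pi)^{-1}\|\varphi\|_2^2\int\Phi_S$.
\end{enumerate}
\end{prop}

\begin{proof}
For the first statement, take residues in (a), and use (b) and (\ref{arch}). For the second, write a point in the support of the integrand of $I_S$ as $ua\kappa$. As $\Phi_S$ is supported in $\Z_S^n$, we have $|a_n|_p\leqslant1$ for $p\in S$. Then (\ref{support}) gives $|\det a|_S\leqslant q^\dd$. Hence
\[I_S(1+\ep,W_S,\Phi_S)\leqslant q^{\ep\dd}I_S(1,W_S,\Phi_S).\]
We conclude by (a), (b), (d), (\ref{arch}) and the first statement.
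\end{proof}

\section{Simple types and a choice of basis}\label{SecTypes}

\textit{In this section and the next, $p$ is a prime and $G$, $N$, $P$ denote groups of $\Q_p$-points.} Let $\pi_p$ be a unitary cuspidal representation of $G$. Following \cite{ALSX}, we call it \emph{minimax} if it comes from a simple stratum $[\mathfrak A,m,0,\beta]$ with $m\geqslant1$, such that $E=\Q_p[\beta]$ has degree $n$ and $\beta$ is minimal. Minimality means that $m=-v_E(\beta)$ is prime to the ramification index $e$ of $E$, and that $p^m\beta^e$ generates the residue field of $E$.

We recall the construction of \cite{BK} in this case. Identify $\Q_p^n$ with $E$. For $k\geqslant1$, let $U^k$ be the group of $u\in G$ such that $(u-1)\p_E^j\subset\p_E^{j+k}$ for all $j$. With $k_H=\lfloor m/2\rfloor+1$ and $k_J=\lfloor(m+1)/2\rfloor$, put
\[H^1=(1+\p_E)U^{k_H},\quad J^1=(1+\p_E)U^{k_J},\quad J=\of_E^\times U^{k_J},\quad\bJ=E^\times U^{k_J}.\]
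Then $\pi_p$ is compactly induced from an irreducible unitary representation $\Lambda$ of $\bJ$. The group $H^1$ acts in $\Lambda$ by a simple character $\theta$. This character is normalised by $\bJ$, is trivial on $U^{m+1}$, and satisfies
\[\theta(1+x)=\psi_p(\mathrm{tr}(\alpha x))\quad\text{for }1+x\in U^{k_H},\qquad\text{where }\alpha=\beta/p.\]
The restriction of $\Lambda$ to $J^1$ is the unique irreducible representation of $J^1$ containing $\theta$, and it has dimension $[J^1:H^1]^{1/2}$. The conductor of $\pi_p$ is $Q_p^n$, where $Q_p=p^{1+m/e}=|\alpha|$.

\begin{df}\label{defmin}
A \emph{minimal vector} in $\pi_p$ is a $G$-translate of a nonzero vector in $\Lambda$. A global form $\varphi\in\pi$ is of \emph{minimal type} if it is a pure tensor, is spherical outside a nonempty finite set $S$ of primes, and for each $p\in S$ its component is a minimal vector in a minimax representation.
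\end{df}

The exponent of the conductor of $\pi_p$ is divisible by $2n$ exactly when $e=1$ and $m$ is odd. Put $p^*=2$ in this case, and $p^*=p$ otherwise. We write $x\sim x'$ if $(p^*)^{-c}\leqslant x/x'\leqslant(p^*)^c$, with $c$ depending only on $n$.

For $1\leqslant i\leqslant n$, choose a power $\tau_i$ of $p$ such that $w_i=\tau_i\alpha^{i-1}$ lies in $\of_E\setminus p\of_E$. By minimality, the $w_i$ are the products of $e$ elements of valuations $0,\dots,e-1$ with $n/e$ units lifting a basis of the residue field. So they form a $\Z_p$-basis of $\of_E$, and each $\p_E^j$ is spanned by multiples of the $w_i$. We use this basis to identify $E$ with $\Q_p^n$, and put
\[t=t_p=\tau_n^{-1}\diag(\tau_1,\dots,\tau_n).\]

\begin{prop}\label{basis}
With this choice of basis we have:
\begin{enumerate}
\item $J\subset K_p$, and $\dim\Lambda\sim1$.
\item There are powers $q_{1,p}\mid q_p$ of $p$, with $q_{1,p}\sim Q_p^{1/2}$ and $q_p\sim Q_p$, such that $K_p(q_{1,p})\subset H^1$ and $K_p(q_p)\subset U^{m+1}$.
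\item $|t_i/t_{i+1}|>1$ for all $i$, $\delta(t)\sim Q_p^\hh$ and $|\det t|\sim Q_p^\dd$.
\item $N\cap\bJ=N\cap U^{k_J}$, and $\theta=\psi_t$ on $N\cap H^1$.
\item $\vol(J)\sim Q_p^{-\dd}$ and $\vol(N\cap J)\sim Q_p^{-\dd/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
The group $J$ preserves $\of_E$. We have $[J^1:H^1]\leqslant p^{n^2}$, and $J^1=H^1$ if $m$ is odd. This gives the first statement. The second follows from
\begin{equation}\label{sandwich}
K_p(p^{\lceil k/e\rceil+1})\subset U^k\subset K_p(p^{\lfloor k/e\rfloor}),
\end{equation}
together with the equality $U^k=K_p(p^k)$ when $e=1$. For $i<n$ we have $\alpha w_i=(t_i/t_{i+1})w_{i+1}$. Moreover $p^{-1}<|w_i|\leqslant1$, with $|w_i|=1$ if $e=1$, and $|\alpha|=Q_p>p$. This gives the third statement.

Suppose that $xu$, with $x\in E^\times$ and $u\in U^k$, fixes a vector $v\neq0$ of $E$. As $uv\in v(1+\p_E^k)$, we get $x\in1+\p_E^k\subset U^k$. Since $N$ fixes $w_1$, it follows that $N\cap\bJ=N\cap U^{k_J}$ and $N\cap H^1=N\cap U^{k_H}$. For $x$ strictly upper triangular, the formula for $\alpha w_i$ gives $\mathrm{tr}(\alpha x)=\sum_i(t_i/t_{i+1})x_{i,i+1}$. This proves the fourth statement.

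Finally $p^{k_J/e}\sim Q_p^{1/2}$. So (\ref{sandwich}), or the equality which replaces it when $e=1$, gives $\vol(U^{k_J})\sim Q_p^{-n^2/2}$ and $\vol(N\cap U^{k_J})\sim Q_p^{-\dd/2}$. Also $[J:U^{k_J}]=[\of_E^\times:1+\p_E^{k_J}]\sim Q_p^{n/2}$.
\end{proof}

\section{Explicit Whittaker functions and their integrals}\label{SecWhit}

We keep the notations of the last section. By Proposition \ref{basis}, $\psi_t$ and $\theta$ define a character of $(N\cap J^1)H^1$. The representation of $J^1$ induced from this character is a multiple of $\Lambda|_{J^1}$. So, by Frobenius reciprocity, there is a linear form $\ell$ of norm one on $\Lambda$ which transforms under $N\cap\bJ$ by $\psi_t$. For $v\in\Lambda$, define a function $W_v$ supported on $Nt\bJ$ by
\[W_v(utj)=\psi(u)\,\ell(\Lambda(j)v),\qquad u\in N,\ j\in\bJ.\]
The map $v\mapsto W_v$ is $\bJ$-equivariant, so it extends to the Whittaker model map of $\pi_p$. These are the explicit Whittaker functions of Bushnell--Henniart \cite{BH} and Pa\v{s}k\=unas--Stevens \cite{PS}. If $\|v\|=1$ and $j_0\in\bJ$, Schur orthogonality gives
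\begin{equation}\label{schur}
\frac1{\vol(J)}\int_J|\ell(\Lambda(jj_0)v)|^2dj=\frac1{\dim\Lambda}.
\end{equation}
The next statement is the computation of \cite{KM} in the minimax case, with the volume made explicit.

\begin{prop}\label{testmin}
Let $v\in\Lambda$ be a unit vector. There is an integer $k_0\in(-e,0]$ such that
\[I_p(s,W_v,\1_{\Z_p^n})=\frac{\vol(J)\,|\det t|^s}{\dim\Lambda\cdot\delta(t)\,\vol(N\cap J)}\cdot\frac{p^{-k_0ns/e}}{1-p^{-ns/e}}.\]
In particular $I_p(1,W_v,\1_{\Z_p^n})\sim Q_p^{-(\hh-\dd/2)}$.
\end{prop}

\begin{proof}
Let $\varpi_E$ be a uniformiser of $E$. The support of $W_v$ is the union of the sets $NtJ\varpi_E^k$, $k\in\Z$. On the $k$-th set $|\det|$ equals $|\det t|p^{-kn/e}$, so the union is disjoint. For $g$ in the $k$-th set, $\eta_ng$ is integral if and only if the last coordinate is integral on $\p_E^k$. This means that $p^{-1}w_n\notin\p_E^k$, that is $k\geqslant k_0=v_E(w_n)-e+1$. By (\ref{coset}) and (\ref{schur}), the integral of $|W_v|^2$ over each set is
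\[\frac{\vol(J)}{\dim\Lambda\cdot\delta(t)\,\vol(N\cap J)}.\]
Summing over $k\geqslant k_0$ gives the formula. By Proposition \ref{basis}, the exponent of $Q_p$ at $s=1$ is $-\dd+\dd-\hh+\dd/2$.
\end{proof}

In a general representation there is no Whittaker function with such small support on $G$. It is enough, however, to control the support on $P$, provided we shrink the Schwartz function. The vector below is of the kind introduced by Howe (cf.\ \cite{Ba}). The point is that it exists at every level at which there are fixed vectors.

\begin{prop}\label{testgen}
Let $\pi_p$ be any unitary generic irreducible representation of $G$ with $\pi_p^{K_p(q)}\neq0$, where $p\mid q$. Put $t=\diag(q^{1-n},\dots,q^{-1},1)$ and $\Phi_p=\1_{\eta_n+q\Z_p^n}$. There is $W\in W(\pi_p,\psi_p)^{K_p(q)}$ such that $W(t)=1$ and
\[I_p(1,W,\Phi_p)\asymp|q|_p^{\hh}\int\Phi_p.\]
\end{prop}

\begin{proof}
Let $W_0\neq0$ be fixed by $K_p(q)$. After translating by $K_p$, we may assume that $W_0(a)=1$ for some diagonal $a$. By (\ref{support}), $c=t^{-1}a$ satisfies $|c_i|\leqslant|c_j|$ for $i<j$. Hence $cK_p(q)c^{-1}$ contains the group $B^-(q)$ of lower triangular matrices in $K_p(q)$. So $W_1=\rho(c)W_0$ is fixed by $B^-(q)$, and $W_1(t)=1$.

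As $K_p(q)=(N\cap K_p(q))B^-(q)$, the average $W_2$ of $W_1$ over $N\cap K_p(q)$ is fixed by $K_p(q)$. As $\psi_t$ is trivial on $N\cap K_p(q)$, we still have $W_2(t)=1$. Put
\[W=\int_{N(\Z_p)}\psi_t(u)^{-1}\rho(u)W_2\,du.\]
Then $W$ is fixed by $K_p(q)$, transforms under $N(\Z_p)$ by $\psi_t$, and $W(t)=1$.

We claim that on $PK_p(q)$ the function $W$ is supported on $NtK_p(q)$. Put $W'(g)=W(tg)$, and embed $\GL_k$ in the upper left corner of $G$. Suppose that $W'(x)\neq0$, with $x\in\GL_k(\Q_p)$ and $1\leqslant k\leqslant n-1$. For $z\in\Z_p^k$, let $u(z)\in N$ have $z$ above the diagonal in column $k+1$, and zeros elsewhere above the diagonal. From $xu(z)=u(xz)x$ we obtain
\[\psi_p(q^{-1}(xz)_k)=\psi_p(q^{-1}z_k)\quad\text{for all }z\in\Z_p^k.\]
So the last row of $x$ is congruent to $(0,\dots,0,1)$ modulo $q$, and $x\in N\,\GL_{k-1}(\Q_p)K_p(q)$. Since $P=N\,\GL_{n-1}(\Q_p)$, the claim follows by descending induction on $k$.

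The support of $g\mapsto\Phi_p(\eta_ng)$ is $PK_p(q)$. So (\ref{coset}) gives
\[I_p(1,W,\Phi_p)=\frac{|\det t|\,\vol(K_p(q))}{\delta(t)\,\vol(N\cap K_p(q))}\asymp|q|_p^{-\dd+n^2+\hh-\dd}=|q|_p^{\hh+n}.\]
Finally $\int\Phi_p=|q|_p^n$.
\end{proof}

\begin{rem}\label{remABN}
The existence of a $K_p(q)$-fixed Whittaker function which does not vanish at $t$ is proved in \cite{ABN} for $p>2n$, using types, and is expected there for all $p$. The construction of $W_2$ above, which is the usual argument with an Iwahori factorisation, proves it for every generic irreducible representation over any non-archimedean local field.
\end{rem}

\section{Large values}\label{SecLower}

We return to the global notations.

\begin{prop}\label{lowerA}
If $V(\pi,q)\neq0$, it contains a form $\varphi\neq0$ with $\|\varphi\|_\infty\gg q^{\hh/2-\ep}\LL(\pi)^{-1/2}\|\varphi\|_2$.
\end{prop}

\begin{proof}
Let $W_S$ be the product of the functions of Proposition \ref{testgen}. By (\ref{arch}) we have $\|\varphi\|_\infty\geqslant\|W_\varphi\|_\infty\gg1$. By Proposition \ref{RS} we have $\|\varphi\|_2^2=q^{-\hh+o(1)}\LL(\pi)$.
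\end{proof}

Now let $\varphi$ be of minimal type. Translation does not change its norms, and neither does scaling change their ratios. So we may assume that $W_S=\bigotimes_{p\in S}W_{v_p}$, with unit vectors $v_p$ as in Section \ref{SecWhit}. Put
\[Q=\prod_{p\in S}Q_p=C^{1/n},\qquad q=\prod_{p\in S}q_p,\qquad q_1=\prod_{p\in S}q_{1,p}.\]
Then $\varphi\in V(\pi,q)$, and $\varphi$ is an eigenvector of $K(q_1)$. We write $x\lesssim x'$ if $x\ll C^\ep b^{O(1)}x'$ for every $\ep$, and $x\approx x'$ if this holds in both directions. A product over $S$ of relations $\sim$ is a relation $\approx$. In particular $q\approx Q$ and $q_1\approx Q^{1/2}$.

\begin{prop}\label{lowerB}
If $\varphi$ is of minimal type and $2\leqslant r\leqslant\infty$, then
\[\|\varphi\|_r\gtrsim Q^{\frac12(\hh-\frac\dd2)-\frac1r(\hh+\frac\dd2)}\,\LL(\pi)^{-1/2}\,\|\varphi\|_2.\]
\end{prop}

\begin{proof}
Propositions \ref{RS} and \ref{testmin} give $\|\varphi\|_2^2\approx Q^{-(\hh-\dd/2)}\LL(\pi)$. It therefore suffices to prove that $\|\varphi\|_r\gtrsim Q^{-(\hh+\dd/2)/r}$. For $r=\infty$ this follows from $\|\varphi\|_\infty\geqslant\|W_\varphi\|_\infty$, (\ref{arch}) and (\ref{schur}).

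Let $r<\infty$, and put $t=\prod_{p\in S}t_p\in G(\Q)$. Then $t^{-1}=a(y^0)$, where $y^0_k\geqslant1$ and $\delta(a(y^0))\approx Q^\hh$ by Proposition \ref{basis}. As $t$ is rational, $W_\varphi(tg)$ is the Fourier coefficient of $\varphi$ at $g$ for the character $\psi_t$. Moreover $N_0\times N(\widehat\Z)$ contains a fundamental domain for $N(\Q)\backslash N(\A)$. So H\"older's inequality gives
\[\int_{N_0}\int_{K_f}|\varphi(ua(y)\kappa)|^rd\kappa\,du\geqslant\int_{K_f}|W_\varphi(ta(y)\kappa)|^rd\kappa=|W_\mu(a(y/y^0))|^r\prod_{p\in S}\int_{K_p}|W_{v_p}(t_p\kappa)|^rd\kappa.\]
Restrict the integral at $p$ to $N(\Z_p)J$. By (\ref{schur}) and H\"older's inequality, it is at least
\[\frac{\vol(J)}{\vol(N\cap J)}(\dim\Lambda)^{-r/2},\qquad\text{where}\quad\frac{\vol(J)}{\vol(N\cap J)}\sim Q_p^{-\dd/2}.\]
We integrate over $y/y^0\in[1,2]^{n-1}$, using (\ref{siegel}) and (\ref{arch}), and obtain $\|\varphi\|_r^r\gtrsim Q^{-\hh-\dd/2}$.
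\end{proof}

\section{Cusp forms on the Siegel set}\label{SecUpper}

\textit{In this section $\varphi$ is any element of $V(\pi,q)$ with $\|\varphi\|_2=1$.} For a small $c>0$, let $B_c$ be the set of exponentials of real symmetric matrices of norm at most $c$. Put $\Omega=B_c\cdot\{\kappa\in K_\infty:\|\kappa-1\|\leqslant c\}$.

\begin{LM}\label{mean}
Fix $c$ small enough in terms of $n$ and $T$. Then $|\varphi(g)|^2\ll\int_\Omega|\varphi(gh)|^2dh$ for all $g$. Moreover $\|\rho(Y)\varphi\|_\infty\ll_Y\|\varphi\|_\infty$ for $Y$ in the enveloping algebra of $\mathfrak{gl}_n(\R)$.
\end{LM}

\begin{proof}
Fix a smooth bi-$K_\infty$-invariant function $f\geqslant0$ of integral one, supported in $B_cK_\infty$. Then $\rho(f)\varphi=\lambda\varphi$, where $\lambda$ is the integral of $f$ against the spherical function of $\pi_\infty$. As $\mu$ is bounded, $|\lambda|\geqslant1/2$ if $c$ is small. The first statement follows from the Cauchy--Schwarz inequality and the right $K_\infty$-invariance of $\varphi$. The second follows by differentiating $f$.
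\end{proof}

The next lemma is the classical argument for the rapid decay of cusp forms (cf.\ \cite[I.2]{MW}), with the dependence on the level retained.

\begin{LM}\label{decay}
For $g=ua(y)\kappa\in\Sg\times K_f$, every $k$ and every integer $M\geqslant1$, we have $|\varphi(g)|\ll_M(q/y_k)^M\|\varphi\|_\infty$.
\end{LM}

\begin{proof}
Let $n(x)$, for $x\in\Mat_{k,n-k}(\R)$, run through the unipotent radical of the standard parabolic subgroup of type $(k,n-k)$. As $\kappa$ normalises $K(q)$, the function $F(x)=\varphi(n(x)g)$ is periodic modulo $q\Mat_{k,n-k}(\Z)$. It has mean zero because $\varphi$ is cuspidal. Its derivatives also have mean zero, so repeated use of the mean value inequality bounds $|F(0)|$ by $O_M(q^M)$ times the maximum of its derivatives of order $M$.

Conjugation by $(ua(y))^{-1}$ sends $n(x)$ to $n(x')$, where $x\mapsto x'$ is linear of norm $\ll1/y_k$. Indeed $u$ is bounded, and $y_{ij}\gg y_k$ for $i\leqslant k<j$. By Lemma \ref{mean}, the derivatives of $F$ of order $M$ are therefore $\ll_My_k^{-M}\|\varphi\|_\infty$.
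\end{proof}

We come to the main estimate.

\begin{prop}\label{point}
Let $q_1$ be a divisor of $q$ such that $|\varphi|$ is right $K(q_1)$-invariant. Then:
\begin{enumerate}
\item For $g=ua(y)\kappa\in\Sg\times K_f$,
\[|\varphi(g)|^2\ll q^\ep\,\LL(\pi)^{-1}\,q_1^{2\dd}\,\Pi(y)^{-1}\prod_{i<j}\Big(1+\frac{y_{ij}}{q_1}\Big).\]
\item For the measure in (\ref{siegel}), $\int_{\Sg\times K_f}|\varphi|^2\,\Pi(y)\ll q^\ep\LL(\pi)^{-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to prove both statements with $D(y)$ in place of $\Pi(y)$. Indeed, the form $g\mapsto\varphi(g^\iota)$ lies in $V(\pi^\vee,q)$ and satisfies the same hypotheses, and $\LL(\pi^\vee)=\LL(\pi)$. So we then obtain them with $D^*(y)=\prod_ky_k^{n-k}$ as well, and $\Pi=(DD^*)^{1/2}\leqslant\max(D,D^*)$.

For the second statement take $\Phi_S=\1_{\Z_S^n}$. The term $\xi=\eta_n$ shows that $E(g,1+\ep)\gg D(y)$ on $\Sg\times K_f$. We conclude by (a), (\ref{siegel}) and Proposition \ref{RS}.

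For the first statement, replace $\varphi$ by $\rho(\kappa)\varphi$. This preserves the hypotheses, so we may assume that $\kappa=1$. Put $\Omega'=\Omega\times K(q_1)$. As $\vol(K(q_1))\geqslant q_1^{-n^2}$, Lemma \ref{mean} gives
\begin{equation}\label{step1}
|\varphi(g)|^2\ll q_1^{n^2}\int_{\Omega'}|\varphi(gh)|^2dh.
\end{equation}
Take $\Phi_S=\1_{\eta_n+q_1\Z_S^n}$, whose integral is $q_1^{-n}$. For $h\in\Omega'$ we have $\eta_ngh=\eta_nh$, so that
\[\Phi(\eta_ngh)|\det gh|^{1+\ep}\gg D(y).\]
Let $\mathcal N$ be the number of $\gamma\in P(\Q)$ such that $g^{-1}\gamma g\in\Omega'\Omega'^{-1}$. The map $h\mapsto P(\Q)gh$, from $\Omega'$ to $P(\Q)\backslash G(\A)$, has fibres of cardinality at most $\mathcal N$. By Proposition \ref{RS},
\begin{equation}\label{step2}
D(y)\int_{\Omega'}|\varphi(gh)|^2dh\ll\mathcal N\,I(1+\ep,\varphi,\Phi_S)\ll\mathcal N\,q^{O(\ep)}\LL(\pi)^{-1}q_1^{-n}.
\end{equation}

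It remains to bound $\mathcal N$. A matrix $\gamma$ counted by $\mathcal N$ is integral and congruent to $1$ modulo $q_1$. Write $a=a(y)$. As $a^{-1}ua$ and its inverse are bounded on $\Sg$, the relation $g^{-1}\gamma g=1+O(c)$ at infinity implies $a^{-1}\gamma a=1+O(c)$. The constants here depend only on $n$. Thus $(\gamma-1)_{ij}\ll c\,a_i/a_j$ for all $i,j$.

For $i\geqslant j$ we have $a_i/a_j\ll1$, so $(\gamma-1)_{ij}=0$ if $c$ was chosen small enough. For $i<j$, the entry $\gamma_{ij}$ is a multiple of $q_1$ of size $\ll y_{ij}$. Hence $\mathcal N\ll\prod_{i<j}(1+y_{ij}/q_1)$. We combine this with (\ref{step1}) and (\ref{step2}), noting that $n^2-n=2\dd$.
\end{proof}

\section{Sup-norms and $L^r$-norms}\label{SecMain}

We must maximise the bound of Proposition \ref{point}. For $\sigma\in\{\frac12,1\}$ put
\[H_\sigma(y)=q^{2\sigma\dd}\,\Pi(y)^{-1}\prod_{i<j}\Big(1+\frac{y_{ij}}{q^\sigma}\Big).\]

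\begin{LM}\label{convex}
Suppose that $1\leqslant y_k\leqslant q$ for all $k$.
\begin{enumerate}
\item If $n\geqslant5$, then $H_1(y)\ll q^\hh$.
\item If $n\geqslant4$, then $H_{1/2}(y)\ll q^{\hh-\dd/2}$.
\item If $n\geqslant4$ and $\nu\geqslant r_n/2-1$, then $H_{1/2}(y)^\nu\,\Pi(y)^{-1}\ll_\nu q^{\nu(\hh-\dd/2)-\dd}$.
\end{enumerate}
\end{LM}

\begin{proof}
Write $y_k=q^{x_k}$ and $x_{ij}=x_i+\dots+x_{j-1}$. Then $H_\sigma(y)\asymp q^{F_\sigma(x)}$, where
\[F_\sigma(x)=2\sigma\dd-\frac n2\sum_kx_k+\sum_{i<j}\max(0,x_{ij}-\sigma).\]
At $\1=(1,\dots,1)$ we have $F_\sigma(\1)=\hh-(1-\sigma)\dd$ and $\frac n2\sum_kx_k=\dd$. So the three statements say that $F_1$, $F_{1/2}$ and $\nu F_{1/2}-\frac n2\sum_kx_k$ attain their maximum on $[0,1]^{n-1}$ at $\1$. These functions are convex, so it is enough to compare $\1$ with the other vertices.

Let $x$ be a vertex, let $\Sigma=\{k:x_k=0\}$, and let $s=|\Sigma|\geqslant1$. Let $\mathcal I\leqslant s(s+1)/2$ be the number of nonempty intervals of integers contained in $\Sigma$. The index $k$ occurs in $k(n-k)$ of the sums $x_{ij}$, and exactly $\mathcal I$ of these sums vanish. Hence
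\[\frac{F_\sigma(\1)-F_\sigma(x)}s=\frac1s\sum_{k\in\Sigma}k(n-k)-\frac n2-\frac{\sigma\mathcal I}s.\]
The smallest values of $k(n-k)$ are $n-1$, taken twice, and then $2n-4$, taken at most twice. Using also $s+1\leqslant n$, we get the following lower bounds for the right-hand side.
\[\begin{array}{l|c|c|c}
&\frac1s\sum k(n-k)\geqslant&\sigma=1&\sigma=1/2\\[2pt]\hline
s=1,\text{ or }\Sigma=\{1,n-1\}&n-1&n/2-2&(n-3)/2\\
s=2,\ \Sigma\neq\{1,n-1\}&(3n-5)/2&n-4&n-13/4\\
s=3&(4n-6)/3&5n/6-4&5n/6-3\\
s\geqslant4&(3n-5)/2&(n-5)/2&3n/4-5/2
\end{array}\]
In the first row $\mathcal I=s$, because $n\geqslant4$.

For $n\geqslant5$ the column $\sigma=1$ is nonnegative, which proves the first statement. The column $\sigma=1/2$ is at least $m_n$, where $m_4=1/3$ and $m_n=(n-3)/2$ for $n\geqslant5$. This proves the second statement. It also proves the third as soon as $\nu m_n\geqslant n/2$, which is the condition $\nu\geqslant r_n/2-1$.
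\end{proof}

\begin{thm}\label{mainA}
Let $n\geqslant5$ and $q\geqslant2$, and suppose that $V(\pi,q)\neq0$. Then every $\varphi\in V(\pi,q)$ satisfies
\[\|\varphi\|_\infty\ll q^{\frac{n(n^2-1)}{12}+\ep}\LL(\pi)^{-1/2}\|\varphi\|_2.\]
For all $n\geqslant2$, some nonzero $\varphi\in V(\pi,q)$ satisfies the reverse inequality with $-\ep$ in place of $\ep$.
\end{thm}

\begin{proof}
The last statement is Proposition \ref{lowerA}. For the first, let $\|\varphi\|_2=1$. Cusp forms are bounded. By Lemma \ref{decay} with $M=1$, there is a constant $c_1$ such that $|\varphi(g)|\leqslant\frac12\|\varphi\|_\infty$ whenever some $y_k$ exceeds $c_1q$. So $\|\varphi\|_\infty$ is the supremum of $|\varphi|$ over the part of $\Sg\times K_f$ on which all $y_k\leqslant c_1q$.

On this part, Proposition \ref{point} with $q_1=q$ gives $|\varphi(g)|^2\ll q^\ep\LL(\pi)^{-1}H_1(y)$. Moving each $y_k$ to the nearest point of $[1,q]$ changes $H_1(y)$ by a bounded factor. So $H_1(y)\ll q^\hh$ by Lemma \ref{convex}.
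\end{proof}

\begin{thm}\label{mainB}
Let $n\geqslant4$ and $r_n\leqslant r\leqslant\infty$. If $\varphi\in\pi$ is of minimal type, then
\[\|\varphi\|_r\approx C^{(n-1)\left(\frac{2n-1}{24}-\frac{2n+5}{12r}\right)}\LL(\pi)^{-1/2}\|\varphi\|_2.\]
The lower bound holds for all $n\geqslant2$ and $2\leqslant r\leqslant\infty$.
\end{thm}

\begin{proof}
We have $C=Q^n$, and
\[\hh-\frac\dd2=\frac{n(n-1)(2n-1)}{12},\qquad\hh+\frac\dd2=\frac{n(n-1)(2n+5)}{12}.\]
So the lower bound is Proposition \ref{lowerB}. For the upper bound we translate $\varphi$ as in Section \ref{SecLower}, and scale it so that $\|\varphi\|_2=1$. Then $\varphi\in V(\pi,q)$ and $|\varphi|$ is $K(q_1)$-invariant, with $q\approx Q$ and $q_1\approx q^{1/2}$. Proposition \ref{point} gives
\begin{equation}\label{pointmin}
|\varphi(g)|^2\lesssim\LL(\pi)^{-1}H_{1/2}(y)\qquad\text{on }\Sg\times K_f.
\end{equation}
Arguing as in the last proof, with the second statement of Lemma \ref{convex}, we obtain
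\begin{equation}\label{supmin}
\|\varphi\|_\infty^2\lesssim\LL(\pi)^{-1}Q^{\hh-\dd/2}.
\end{equation}
This is the case $r=\infty$.

Now let $r<\infty$, and put $\nu=r/2-1$. Split $\Sg\times K_f$ into the part $\mathcal R$ on which all $y_k\leqslant q^{1+\ep}$, and its complement. On $\mathcal R$, moving each $y_k$ into $[1,q]$ changes $H_{1/2}$ and $\Pi$ by factors $q^{O(\ep)}$, up to constants. By (\ref{pointmin}), the third statement of Lemma \ref{convex} and the second statement of Proposition \ref{point},
\[\int_{\mathcal R}|\varphi|^r\leqslant\sup_{\mathcal R}\big(|\varphi|^{2\nu}\Pi^{-1}\big)\int_{\Sg\times K_f}|\varphi|^2\,\Pi\ \lesssim\ q^{O(\ep)}\LL(\pi)^{-r/2}Q^{\nu(\hh-\dd/2)-\dd}.\]
The exponent of $Q$ is $\frac r2(\hh-\frac\dd2)-(\hh+\frac\dd2)$, as required. The complement of $\mathcal R$ has bounded volume, and on it $|\varphi|\ll_Mq^{-\ep M}\|\varphi\|_\infty$ by Lemma \ref{decay}. By (\ref{supmin}), its contribution satisfies the same bound once $M$ is large enough. We conclude by (\ref{siegel}).
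\end{proof}

\begin{thebibliography}{99}

\bibitem{ALSX} M. Adrian, B. Liu, S. Stevens and P. Xu, On the Jacquet conjecture on the local converse problem for $p$-adic $\GL_N$, \emph{Represent. Theory} 20 (2016).

\bibitem{ABN} E. Assing, V. Blomer and P. D. Nelson, Local analysis of the Kuznetsov formula and the density conjecture, arXiv:2404.05561.

\bibitem{Ba} E. M. Baruch, On the gamma factors attached to representations of $U(2,1)$ over a $p$-adic field, \emph{Israel J. Math.} 102 (1997).

\bibitem{BHM} V. Blomer, G. Harcos and P. Maga, Analytic properties of spherical cusp forms on $\GL(n)$, \emph{J. Anal. Math.} 140 (2020).

\bibitem{BHMM} V. Blomer, G. Harcos, P. Maga and D. Mili\'cevi\'c, The non-spherical sup-norm problem for $\GL(n)$ and generalized spherical functions, arXiv:2609.19121.

\bibitem{BM} V. Blomer and P. Maga, Subconvexity for sup-norms of automorphic forms on $\mathrm{PGL}(n)$, arXiv:1405.6691.

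\bibitem{BT} F. Brumley and N. Templier, Large values of cusp forms on $\GL_n$, \emph{Selecta Math.} 26 (2020).

\bibitem{BH} C. J. Bushnell and G. Henniart, Supercuspidal representations of $\GL_n$: explicit Whittaker functions, \emph{J. Algebra} 209 (1998).

\bibitem{BK} C. J. Bushnell and P. C. Kutzko, \emph{The admissible dual of $\GL(N)$ via compact open subgroups}, Ann. of Math. Studies 129, Princeton, 1993.

\bibitem{Hu} Y. Hu, Sup norm on $\mathrm{PGL}_n$ in depth aspect, arXiv:1809.00617.

\bibitem{HNS} Y. Hu, P. D. Nelson and A. Saha, Some analytic aspects of automorphic forms on $\GL(2)$ of minimal type, \emph{Comment. Math. Helv.} 94 (2019).

\bibitem{IS} H. Iwaniec and P. Sarnak, $L^\infty$ norms of eigenfunctions of arithmetic surfaces, \emph{Ann. of Math.} 141 (1995).

\bibitem{JS} H. Jacquet and J. A. Shalika, On Euler products and the classification of automorphic representations I, II, \emph{Amer. J. Math.} 103 (1981).

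\bibitem{KM} R. Kurinczuk and N. Matringe, Test vectors for local cuspidal Rankin--Selberg integrals, \emph{Nagoya Math. J.} 233 (2019).

\bibitem{Li} X. Li, Upper bounds on $L$-functions at the edge of the critical strip, \emph{Int. Math. Res. Not.} (2010).

\bibitem{LRS} W. Luo, Z. Rudnick and P. Sarnak, On the generalized Ramanujan conjecture for $\GL(n)$, \emph{Proc. Sympos. Pure Math.} 66, Part 2 (1999).

\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, 1995.

\bibitem{MS} W. M\"uller and B. Speh, Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$, \emph{Geom. Funct. Anal.} 14 (2004).

\bibitem{PS} V. Pa\v{s}k\=unas and S. Stevens, On the realization of maximal simple types and epsilon factors of pairs, \emph{Amer. J. Math.} 130 (2008).

\bibitem{St} E. Stade, Archimedean $L$-factors on $\GL(n)\times\GL(n)$ and generalized Barnes integrals, \emph{Israel J. Math.} 127 (2002).

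\bibitem{Te} N. Templier, Large values of modular forms, \emph{Camb. J. Math.} 2 (2014).

\bibitem{To} R. Toma, \emph{The sup-norm problem for automorphic forms in higher rank}, Dissertation, Universit\"at Bonn, 2024.

\end{thebibliography}

\end{document}
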